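\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wm}{W_{\max}}
\newcommand{\ball}{\operatorname{ball}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\pth}{\rightsquigarrow}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Extend}{\textsc{Extend}}

\title{Weighted $2$-APASP in $O(n^{2.106})$ Runtime,\\ and Combinatorially in $\tO(n^{7/3})$ Runtime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Saggi and Sapir [arXiv'26] computed stretch-$2$ estimates for all pairs in an undirected graph with polynomially bounded integer weights in $O(n^{2.17157288})$ time. For stretch $2+\eps$, the algorithm of Dory, Forster, Kirkpatrick, Nazari, Vassilevska Williams and de Vos [SODA'24] now takes $O(n^{2.14644661})$ time. Without fast matrix multiplication, the best bound for stretch $2$ in dense weighted graphs is the $\tO(n^{5/2})$ of Baswana and Kavitha [FOCS'06 and SICOMP'10].

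We improve all three bounds. Our first algorithm is combinatorial and achieves stretch $2$ for arbitrary nonnegative real weights in $\tO(n^{7/3})$ time. Our second algorithm achieves stretch exactly $2$ for integer weights at most $\Wm$ in
$\tO\bigl(n^{2+b}+n^{\omega(1,1-2b,1)+o(1)}\log^{O(1)}\Wm\bigr)$
time, for any $b\in(0,\frac13]$. With current bounds on rectangular matrix multiplication this is $O(n^{2.10566244}\log^{O(1)}\Wm)$. These results answer both questions posed in the conclusion of Saggi and Sapir.

The main new ingredient is the use of pivots that lie two hops away from the shortest path and are already known to be close to its target. After a sparse set of shortcuts removes large common neighborhoods, a count of two-hop paths shows that the vertices without such a pivot are incident to few edges.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m$ edges and nonnegative weights, and let $\delta(u,v)$ denote distance in $G$. An \emph{$\alpha$-APASP} (All-Pairs Approximate Shortest Paths) is a table $d$ with
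\[
\delta(u,v)\le d[u,v]\le\alpha\cdot\delta(u,v)\qquad\text{for all }u,v\in V .
\]
Dor, Halperin and Zwick~\cite{DHZ} reduced Boolean matrix multiplication to $\alpha$-APASP for every $\alpha<2$. Stretch $2$ is therefore the first value at which we can expect to beat the cost of a square matrix product.

An algorithm is called \emph{algebraic} if it uses Fast Matrix Multiplication (FMM), and \emph{combinatorial} otherwise. We write $\omega(a,b,c)$ for the exponent of an $n^a\times n^b$ by $n^b\times n^c$ product, and $\omega=\omega(1,1,1)$. OpenAI~\cite{OpenAI} proved $\omega\le\frac94$, and rectangular bounds followed~\cite{Uzn,ABZ}.

Saggi and Sapir~\cite{SS} gave the first weighted $2$-APASP algorithm with exponent below $\omega$. For integer weights at most $\Wm$ it takes
$\tO(n^{2+a}+n^{a+\omega(1-a,1,1-a)+o(1)}\log^2\Wm)$ time, and its exponent is currently $2.17157288$. Stretch $2+\eps$ was known to be cheaper. Dory, Forster, Kirkpatrick, Nazari, Vassilevska Williams and de Vos~\cite{DFK} obtain it in $\tO(n^{2+a}+n^{\omega(1,1-a,1)+o(1)}\log\Wm)$ time, and this exponent is currently $2.14644661$. Saggi and Sapir ask the following.

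\begin{question}[{\cite[Question 3]{SS}}]\label{q:alg}
Is stretch exactly $2$ achievable with the dependence on $n$ that~\cite{DFK} achieve for stretch $2+\eps$?
\end{question}

The best combinatorial bound for weighted $2$-APASP is $\tO(n^2+m\sqrt n)$, by Baswana and Kavitha~\cite{BK}. For dense graphs it equals the earlier $\tO(n^{5/2})$ bound of Cohen and Zwick~\cite{CZ}.

\begin{question}[{\cite[Question 4]{SS}}]\label{q:comb}
Does weighted $2$-APASP have a combinatorial algorithm with runtime $\tO(n^{5/2-\eta})$ for a constant $\eta>0$?
\end{question}

We answer both questions positively. For Question~\ref{q:alg} we go further, and beat the bound for stretch $2+\eps$ by a polynomial factor.

\subsection{Our Results}

Both algorithms are randomized. Their output is always correct, and their runtime bounds hold with high probability.

\begin{theorem}\label{thm:alg}
For every fixed $b\in(0,\frac13]$, a $2$-APASP of an undirected graph with nonnegative integer weights at most $\Wm$ can be computed in
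\[
\tO\bigl(n^{2+b}+n^{\omega(1,1-2b,1)+o(1)}\cdot\log^{O(1)}\Wm\bigr)
\]
time. With the FMM bounds of~\cite{Uzn,ABZ}, the runtime is
\[
n^{\frac{27-\sqrt3}{12}+o(1)}\cdot\log^{O(1)}\Wm=O\bigl(n^{2.10566244}\cdot\log^{O(1)}\Wm\bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:comb}
A $2$-APASP of an undirected graph with nonnegative real weights can be computed by a combinatorial algorithm in $\tO(n^{7/3})$ time. The algorithm only adds, subtracts and compares weights.
\end{theorem}

The gain in Theorem~\ref{thm:alg} does not depend on the recent progress on FMM. The same runtime expression occurs in~\cite{DFK} for a near-additive problem on unweighted graphs. It is evaluated there as $O(n^{2.152})$, while their bound for stretch $2+\eps$ evaluates to $O(n^{2.214})$. Table~\ref{tab} lists the current bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|l|}
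\hline
\textbf{Type}&\textbf{Stretch}&\textbf{Weights}&\textbf{Exponent}&\textbf{Reference}\\\hline\hline
Combinatorial&$2$&real&$5/2$&\cite{CZ,BK}\\
&$7/3$&real&$7/3$&\cite{CZ}\\
&$\mathbf 2$&real&$\mathbf{7/3}$&Theorem~\ref{thm:comb}\\\hline
Algebraic&$2$&real&$2.25$&\cite{Zwick,BKW}\\
&$2$&integer&$2.17157288$&\cite{SS}\\
&$2+\eps$&integer&$2.14644661$&\cite{DFK}\\
&$7/3+\eps$&integer&$2.10566244$&\cite{RS}\\
&$\mathbf 2$&integer&$\mathbf{2.10566244}$&Theorem~\ref{thm:alg}\\\hline
\end{tabular}
\caption{Exponents for dense weighted graphs under current FMM bounds. The earlier algebraic entries are as evaluated in~\cite{SS}. Rows with integer weights carry a factor $\log^{O(1)}\Wm$.}
\label{tab}
\end{table}

\subsection{Related Results}

Our two runtimes were previously known for weaker guarantees, such as the stretches $\frac73$ and $\frac73+\eps$ in Table~\ref{tab}. Closer still, the appendices of~\cite{SS} obtain estimates at most $2\delta(u,v)+W_2$ in $\tO(n^{7/3})$ time, and at most $(2+\eps)\delta(u,v)+W_2$ in the time of Theorem~\ref{thm:alg}. Here $W_2$ is the second largest edge weight on a shortest path. We remove both $W_2$ and $\eps$. For unweighted graphs, stretch $2$ takes $\tO(n^{9/4})$ time combinatorially~\cite{Rod} and $n^{2+o(1)}$ time algebraically~\cite{DFK,SY}, the latter by current FMM bounds.

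We build on several known ideas.
\begin{itemize}[itemsep=1pt]
\item Sampled pivots, balls and Dijkstra searches seeded with earlier estimates come from~\cite{ACIM,DHZ,CZ,TZ,BK}. We use the same two-level hierarchy as~\cite{SS}.
\item Approximate $(\min,+)$-products by scaling are due to Zwick~\cite{Zwick}. Subtracting pivot distances before approximating, in order to reach stretch exactly $2$, is due to Saggi and Sapir~\cite{SS}. Our shifted products are a variant that needs no buckets.
\item The count in Lemma~\ref{lem:count} is the argument of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST}. The covering step before it is similar in spirit to the dense piece removal of Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ}.
\item Gupta and Shandilya~\cite{GS}, working in unweighted graphs, also choose between enumeration and a sampled product according to the number of nearby vertices.
\end{itemize}

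\subsection{Organization}

Section~\ref{sec:tool} collects the tools, and Section~\ref{sec:over} describes the ideas. Section~\ref{sec:warm} proves Theorem~\ref{thm:comb} and Section~\ref{sec:fast} proves Theorem~\ref{thm:alg}. Both rely on a procedure \Extend, which is constructed in Section~\ref{sec:ext}. Section~\ref{sec:conc} discusses what remains open.

\section{Toolkit}\label{sec:tool}

\subsection{Basic Graph Notions}

We contract zero-weight edges and treat components separately, so $G$ is simple, connected and positively weighted. We write $u\pth v$ for a shortest path and $x-y$ for a single edge. A factor $\log\Wm$ stands for $\log(1+\Wm)$.

The table $d$ is symmetric. Initially $d[u,u]=0$, $d[u,v]=w(u,v)$ for every edge, and $d[u,v]=n\Wm$ otherwise. To \emph{update} $d[u,v]$ with a value $z$ is to set both $d[u,v]$ and $d[v,u]$ to $\min\{d[u,v],z\}$. Entries therefore never increase.

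Let $F$ be a set of weighted vertex pairs, each with weight at least its distance. The procedure $\Search(X,F)$ runs Dijkstra's algorithm from every $s\in X$. The graph for source $s$ consists of $F$ and an edge $(s,y)$ of weight $d[s,y]$ for every $y\in V$. The procedure updates $d$ with the results.

\begin{observation}\label{obs:search}
$\Search(X,F)$ takes $\tO(|X|(|F|+n))$ time. If $s\in X$ and $Q$ is a walk in $F$ from $y$ to $z$, then the new $d[s,z]$ is at most the old $d[s,y]$ plus $w(Q)$.
\end{observation}

\subsection{Balls and Pivots}

Fix a power of two $t$ with $2\le t\le n^{1/3}$. Sample $S_1\subseteq V$ and then $S_2\subseteq S_1$, keeping each vertex with probability $1/t$ in each step. Add one fixed vertex to both sets. For $i\in\{1,2\}$, let the \emph{pivot} $p_i(u)$ be a vertex of $S_i$ nearest to $u$, and define
\[
r_i(u)=\delta(u,p_i(u)),\qquad
E_i=\bigl\{(x,y)\in E: w(x,y)<\max\{r_i(x),r_i(y)\}\bigr\}.
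\]
Then $E_1\subseteq E_2$. We abbreviate $r=r_2$ and put $\ball(u)=\{x:\delta(u,x)<r(u)\}$. Edges outside $E_2$ are called \emph{heavy}.

\begin{observation}[\cite{TZ}]\label{obs:size}
With high probability, $|S_i|=\tO(n/t^i)$ and $|E_i|=\tO(nt^i)$, and every $u$ has $|\ball(u)|=\tO(t^2)$ and $|\ball(u)\cap S_1|=\tO(t)$.
\end{observation}

\begin{observation}\label{obs:pivot}
If a path $Q$ contains an edge outside $E_i$, then $r_i(z)\le w(Q)$ for every vertex $z$ of $Q$.
\end{observation}
\begin{proof}
Walk from $z$ to the nearer endpoint of that edge. The pivot distance of this endpoint is at most the weight of the edge.
\end{proof}

\begin{observation}\label{obs:balls}
With high probability, all pivots and balls, together with their exact distances, are computed in $\tO(m+nt^4)\subseteq\tO(n^2t)$ time.
\end{observation}
\begin{proof}
One Dijkstra search per level finds the pivots. Let $(z,z')$ be an edge on a shortest path from $u$ to a vertex of $\ball(u)$, with $z$ closer to $u$. Then $w(z,z')<r(u)-\delta(u,z)\le r(z)$. Each $z$ has at most $|\ball(z)|$ edges lighter than $r(z)$. So a search from $u$ that uses only such edges, and stops at radius $r(u)$, takes $\tO(t^4)$ time.
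\end{proof}

Let $F_1$ consist of $E_1$ and the auxiliary edges $(u,s)$ with $s\in\{p_1(u),p_2(u)\}\cup(\ball(u)\cap S_1)$. Each auxiliary edge is weighted by its exact distance. Let $F_2=F_1\cup E_2$. With high probability $|F_i|=\tO(nt^i)$.

\subsection{Matrix Multiplications}

Let $A\star B$ denote the $(\min,+)$-product. Throughout the paper, $\eps=\frac1{32}$ in all algorithms and proofs.

\begin{definition}\label{def:shift}
Let $f$, $g$ and $h$ be functions on the rows of $A$, the inner indices, and the columns of $B$, respectively. A matrix $C$ is a \emph{shifted product} of $A$ and $B$ with \emph{potentials} $(f,g,h)$ if $C\ge A\star B$ and, for all $i,j,l$,
\begin{equation}\label{eq:shift}
C[i,l]\le A[i,j]+B[j,l]+\eps\bigl(|A[i,j]-f(i)-g(j)|+|B[j,l]+g(j)-h(l)|\bigr).
\end{equation}
\end{definition}

The right side of~\eqref{eq:shift} is nondecreasing in $A[i,j]$ and in $B[j,l]$. We may therefore replace these entries by upper bounds, and will do so without comment. The exact product $A\star B$ is a shifted product for all potentials.

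\begin{lemma}\label{lem:shift}
Let $t=\Theta(n^b)$. Suppose that one of the three dimensions is $\tO(n/t^2)$ and the other two are $\tO(n)$. Suppose also that the finite entries are integers and the potentials are multiples of $\frac12$, all of absolute value $O(n\Wm)$. Then a shifted product whose finite entries are integers can be computed in $n^{\omega(1,1-2b,1)+o(1)}\log\Wm$ time.
\end{lemma}
\begin{proof}
Put $A'[i,j]=A[i,j]-f(i)-g(j)$ and $B'[j,l]=B[j,l]+g(j)-h(l)$. Consider the scales $\tau=\frac12,1,2,\dots,O(n\Wm)$. At scale $\tau$, replace each entry of absolute value above $\tau$ by $\infty$, and round the other entries up to multiples of $\eps\tau/4$. Only $O(1)$ distinct values remain, so the $(\min,+)$-product of the rounded matrices reduces to $O(1)$ Boolean products. These have the stated cost, since $\omega(\cdot,\cdot,\cdot)$ is symmetric. Take the minimum over all scales, add $f(i)+h(l)$, and round down.

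Entries were only rounded up, and $A\star B$ is integral, so $C\ge A\star B$. Fix $i,j,l$ with finite entries and let $M=\max\{|A'[i,j]|,|B'[j,l]|\}$. If $M=0$, neither entry is changed by rounding. Otherwise some scale has $M\le\tau<2M$, and its total rounding error is at most $\eps\tau/2\le\eps M$.
\end{proof}

We use the following bound.

\begin{theorem}[\cite{Uzn}; see also~\cite{ABZ}]\label{thm:fmm}
For $k\ge\frac12$, we have $\omega(1,k,1)\le 1+k+\frac1{4k}$.
\end{theorem}

\subsection{Useful Approximations}

\begin{theorem}[Elkin and Neiman~\cite{EN}]\label{thm:en}
Let $G$ be undirected with positive integer weights at most $\Wm$, let $\gamma\in(0,1]$, and let $S\subseteq V$ have size $\tO(n^\gamma)$. For constant $\eps>0$, $(1+\eps)$-approximate distances for all of $S\times V$ can be computed deterministically in $n^{\omega(1,\gamma,1)+o(1)}\log^{O(1)}\Wm$ time.
\end{theorem}

\section{Overview}\label{sec:over}

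\subsection{The Difficult Paths}

We allow $\tO(nt)$ direct work per target $v$, and a few products through $\tO(n/t^2)$ intermediate vertices. The difficult paths have the form $u\pth x\pth v$ with three properties:
\begin{itemize}[itemsep=1pt]
\item the vertex $x$ lies in $\ball(u)$;
\item the distance $D=\delta(x,v)$ is already known;
\item the distance $a=\delta(u,x)$ is at most $D$.
\end{itemize}
There are $\tO(nt^2)$ ball pairs $(u,x)$. Relaxing them all for every target exceeds the budget by a factor of $t$.

\subsection{Pivots Two Hops Away}

For intuition, let all ball pairs have the same length $a$ and view them as the edges of a bipartite graph. Let $Y$ be the set of vertices $x$ at known distance $D$ from $v$.

The usual remedy is a detour through a sampled neighbor of $x$. If $x$ has degree slightly above $t$, this needs a sample of almost $n/t$ vertices. We instead use a walk
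\[
u-x-u'-x'\pth v\qquad\text{with }x'\in Y ,
\]
whose length is $3a+D\le2(a+D)$, and we sample the vertex $x'$. If $x$ has $t^2$ choices for $x'$, a sample of $\tO(n/t^2)$ vertices contains one of them.

Let $Y'$ consist of the vertices of $Y$ with fewer than $t^2$ choices. If the bipartite graph has no $4$-cycle, then $Y'$ spans at most $t^2|Y'|$ two-hop paths. By the Cauchy--Schwarz inequality, $Y'$ is then incident to only $O(nt)$ edges, and we can relax those directly.

The count fails if pairs of vertices have many common neighbors. In that case one shortcut from $x$ to a sampled vertex replaces many edges of $x$ at once. We show that $\tO(t)$ shortcuts per vertex suffice to restore the count.

\subsection{Reaching Stretch Exactly Two}

An approximate product makes a relative error, and a detour may have almost no slack below $2\delta(u,v)$. We show that when the slack is small, each relevant length is close to a fixed multiple of the pivot distance of a nearby vertex. Subtracting these multiples as potentials leaves entries of the order of the slack, and a constant relative error on such entries is affordable.

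\section{Warm Up: Combinatorial $2$-APASP in $\tO(n^{7/3})$ Runtime}\label{sec:warm}

The following lemma is proved in Section~\ref{sec:ext}.

\begin{lemma}\label{lem:ext}
There is a procedure \Extend{} with the following properties. Let $d_0\ge\delta$ be the table when it is called. The procedure keeps $d\ge\delta$, and it ensures
\[
d[u,v]\le2\bigl(\delta(u,x)+d_0[x,v]\bigr)
\quad\text{whenever}\quad x\in\ball(u)\ \text{ and }\ \delta(u,x)\le r(v)\le d_0[x,v].
\]
With high probability it takes $\tO(n^2t)$ time, plus the time for $O(\log n)$ shifted products of dimensions $\tO(n)\times\tO(n/t^2)\times n$.
\end{lemma}

\begin{algo}[\textsc{Combinatorial-2-APASP}]\label{alg:comb}
Let $t$ be the largest power of two not exceeding $n^{1/3}$.
\begin{enumerate}[itemsep=1pt]
\item Initialize $d$. Sample $S_1$ and $S_2$, and compute the pivots, the balls, $F_1$ and $F_2$.
\item Perform four \emph{rounds}, each consisting of $\Search(V,F_1)$ followed by $\Search(S_1,F_2)$.
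\item Call \Extend, computing its products exactly.
\item Update $d[S_2,V]$ with exact distances, by running Dijkstra's algorithm in $G$. Then update $d$ with $d[V,S_2]\star d[S_2,V]$.
\end{enumerate}
\end{algo}

\subsection{Proof of Approximation}

Outside \Extend, every value used in an update is at least the weight of a walk between the two vertices. Hence $d\ge\delta$ throughout.

For the upper bound, fix $u,v\in V$ and a shortest path $P=u\pth v$, and put $\Delta=\delta(u,v)$. Suppose that $P$ has one or two heavy edges. Its \emph{segments} are the heavy edges and the possibly empty subpaths before, between and after them. Its \emph{corners} are the endpoints of the segments. Define
\[
\rho=\min\{r(z): z\text{ is a corner}\},\qquad \sigma=\Delta-2\rho .
\]

\begin{definition}\label{def:rigid}
Such a path is \emph{rigid} if both of the following hold.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
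\item Each segment can be given a \emph{share} $\mu\in\{0,\frac12,1\}$ so that the segment weighs at least $\mu\rho$, every heavy edge has share $1$, and the shares sum to $2$.
\item Every corner $z$ has $r(z)\le\rho+2\sigma$.
\end{enumerate}
\end{definition}

Since $\Delta=2\rho+\sigma$, condition (i) alone implies that $\sigma\ge0$ and that
\begin{equation}\label{eq:share}
\text{consecutive segments of total share $\mu$ have total weight in }[\mu\rho,\ \mu\rho+\sigma].
\end{equation}

The next lemma holds for every admissible $t$ and every implementation of the shifted products.

\begin{lemma}\label{lem:cases}
After Steps 1--3, at least one of the following holds: $d[u,v]\le2\Delta$; the path $P$ is rigid; the path $P$ has at least three heavy edges.
\end{lemma}
\begin{proof}
Call a walk \emph{recorded} if the entry of $d$ for its endpoints is at most its weight. Single vertices and single edges of $G$ are recorded initially. By Observation~\ref{obs:search}, one round lets us extend a recorded walk at one end
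\begin{itemize}[itemsep=1pt]
\item by any walk in $F_1$, or
\item by any walk in $F_2$, provided that the other end lies in $S_1$.
\end{itemize}
Each walk below needs at most four extensions. We distinguish cases by the number of heavy edges.

\medskip\noindent\textbf{No heavy edge.}
If $P$ has at most one edge outside $E_1$, then two extensions record $P$ itself. Otherwise, consider the prefix of $P$ that ends with the first such edge and the suffix that begins with the last. They are edge-disjoint, so $r_1(u)+r_1(v)\le\Delta$ by Observation~\ref{obs:pivot}. By symmetry assume $r_1(u)\le\Delta/2$. Extend the single vertex $p_1(u)$ by $p_1(u)-u\pth v$, and then extend the other end by $p_1(u)-u$. This gives $d[u,v]\le\Delta+2r_1(u)\le2\Delta$.

\medskip\noindent\textbf{Two heavy edges.}
Each heavy edge weighs at least $\rho$. Give these edges share $1$ and the other segments share $0$. Every corner lies on a run of consecutive segments that contains exactly one heavy edge. By~\eqref{eq:share} and Observation~\ref{obs:pivot}, every corner has $r\le\rho+\sigma$. So $P$ is rigid.

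\medskip\noindent\textbf{One heavy edge.}
Write $P=u\pth x-y\pth v$, where $(x,y)$ is heavy, and put $a=\delta(u,x)$ and $c=\delta(y,v)$. The two \emph{sides} $u\pth x$ and $y\pth v$ lie in $E_2$, and $w(x,y)\ge\rho$.

Suppose first that $r(u)\le a$. Then the shares $(1,1,0)$ satisfy (i). By~\eqref{eq:share}, $r(u)\le a\le\rho+\sigma$. The other three corners lie on $x\pth v$, which contains the heavy edge and weighs at most $\rho+\sigma$. So $P$ is rigid. The case $r(v)\le c$ is symmetric. From now on we assume $x\in\ball(u)$ and $y\in\ball(v)$.

\begin{enumerate}[label=(\alph*)]
\item \emph{One side lies in $E_1$.} By symmetry let this side be $y\pth v$. One extension records $x-y\pth v$, so $d_0[x,v]=\delta(x,v)$ when \Extend{} is called. Observation~\ref{obs:pivot} gives $r(v)\le\delta(x,v)$.

If $r(v)\le\Delta/2$, extend the edge $x-y$ by $y\pth v-p_2(v)$, then by $x\pth u$, and then by $p_2(v)-v$. This gives $d[u,v]\le\Delta+2r(v)\le2\Delta$.

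If $r(v)>\Delta/2$, then $a=\Delta-\delta(x,v)<\Delta/2<r(v)\le d_0[x,v]$. Lemma~\ref{lem:ext} gives $d[u,v]\le2\Delta$.
\end{enumerate}
In the remaining cases both sides contain an edge outside $E_1$. Observation~\ref{obs:pivot} then gives $r_1(u),r_1(x)\le a$ and $r_1(y),r_1(v)\le c$.
\begin{enumerate}[label=(\alph*),resume]
\item \emph{$w(x,y)\ge\Delta/2$.} Extend the edge $x-y$ by the following four walks, in this order:
\[
y-p_1(y),\qquad x\pth u-p_1(u),\qquad p_1(y)-y\pth v,\qquad p_1(u)-u .
\]
In the second and third extensions the other end lies in $S_1$, as required. Thus
\[
d[u,v]\le\Delta+2r_1(u)+2r_1(y)\le\Delta+2(a+c)\le2\Delta .
\]

\item \emph{$w(x,y)<\Delta/2$, and $p_1(y)\in\ball(v)$ or $p_1(x)\in\ball(u)$.} By symmetry assume $p_1(y)\in\ball(v)$. Then $F_1$ has an edge $p_1(y)-v$ of weight at most $r_1(y)+c$. Extend $x-y$ by $y-p_1(y)$, then by $x\pth u$, and then by this edge. Since $r_1(y)\le w(x,y)$, we get $d[u,v]\le\Delta+2r_1(y)\le2\Delta$.

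\item \emph{$p_1(y)\notin\ball(v)$ and $p_1(x)\notin\ball(u)$.} Then $r(v)\le c+r_1(y)\le2c$, and likewise $r(u)\le2a$. So the shares $(\frac12,1,\frac12)$ satisfy (i). By~\eqref{eq:share}, $r(u)\le2a\le\rho+2\sigma$, and the same bound holds for $r(v)$. Also $r(x),r(y)\le w(x,y)\le\rho+\sigma$. So $P$ is rigid.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{lem:combapx}
Algorithm~\ref{alg:comb} returns a $2$-APASP.
\end{lemma}
\begin{proof}
If $P$ is rigid, then $\sigma\ge0$, so some corner $z$ has $r(z)\le\Delta/2$. If $P$ has at least three heavy edges, then an endpoint $z$ of the lightest one has $r(z)\le\Delta/3$. In both cases Step~4 gives
\[
d[u,v]\le\delta(u,p_2(z))+\delta(p_2(z),v)\le\Delta+2r(z)\le2\Delta .
\]
Lemma~\ref{lem:cases} covers all other pairs.
\end{proof}

\subsection{Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Step~1 takes $\tO(n^2t)$ time by Observation~\ref{obs:balls}. Each round takes $\tO(n\cdot nt+\frac nt\cdot nt^2)=\tO(n^2t)$ time. An exact product with inner dimension $\tO(n/t^2)$ takes $\tO(n^3/t^2)$ time by the definition, and the Dijkstra searches from $S_2$ fit in the same bound. With Lemma~\ref{lem:ext}, the total is $\tO(n^2t+n^3/t^2)=\tO(n^{7/3})$. Exact products need no potentials, and all other steps only add, subtract and compare weights.
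\end{proof}

\section{$2$-APASP Faster than $n^{2.106}$}\label{sec:fast}

In this section the weights are integers, and all shifted products are computed by Lemma~\ref{lem:shift}. Let $\Lambda=\{1,\frac32,2,\frac52,3\}$. We regard $w$ as a $V\times V$ matrix with $\infty$ on non-edges.

\begin{algo}[\textsc{Algebraic-2-APASP}]\label{alg:fast}
Let $t$ be the largest power of two not exceeding $n^b$.
\begin{enumerate}[itemsep=1pt]
\item Perform Steps 1--3 of Algorithm~\ref{alg:comb}, using Lemma~\ref{lem:shift} for the products in \Extend.
\item Update $d[S_2,V]$ with the estimates of Theorem~\ref{thm:en}, rounded down. Then update $d$ with a shifted product of $d[V,S_2]$ and $d[S_2,V]$ with zero potentials.
\item Repeat three times:
\begin{enumerate}[itemsep=0pt]
\item Run $\Search(S_2,F_2)$.
\item For each $\lambda\in\Lambda$, update $d[S_2,V]$ with a shifted product of $d[S_2,V]$ and $w$ with potentials $(0,\ \lambda r,\ (\lambda+1)r)$.
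\end{enumerate}
\item For each $\lambda\in\Lambda$, update $d$ with a shifted product of $d[V,S_2]$ and $d[S_2,V]$ with potentials $(\lambda r,\ 0,\ (4-\lambda)r)$.
\end{enumerate}
\end{algo}

\subsection{Proof of Approximation}

Distances are integers, so rounding down in Step~2 does not underestimate them. A shifted product is at least the exact product. Hence $d\ge\delta$ throughout, and the entries of $d$ remain integers in $[0,n\Wm]$. By Lemma~\ref{lem:cases}, two kinds of paths remain.

\begin{lemma}\label{lem:three}
If $P$ has at least three heavy edges, then $d[u,v]\le2\Delta$ after Step~2.
\end{lemma}
\begin{proof}
Some vertex $z$ of $P$ has $r(z)\le\Delta/3$. Using the inner index $p_2(z)$ in~\eqref{eq:shift}, we get
\[
d[u,v]\le(1+\eps)^2(\Delta+2r(z))\le\bigl(\tfrac{33}{32}\bigr)^2\cdot\tfrac53\Delta\le2\Delta .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rigid}
If $P$ is rigid, then $d[u,v]\le2\Delta$ after Step~4.
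\end{lemma}
\begin{proof}
Let $z$ be a corner with $r(z)=\rho$, and let $s=p_2(z)$. For a corner $x$, put $\ell_x=\rho+\delta(z,x)$, and let $\lambda_x\in\Lambda$ be $1$ plus the total share of the segments between $z$ and $x$. By~\eqref{eq:share} and condition (ii), for all corners $x,y$ and all $\lambda\ge0$,
\begin{equation}\label{eq:near}
\ell_x\in[\lambda_x\rho,\ \lambda_x\rho+\sigma],\qquad
\lambda r(y)\in[\lambda\rho,\ \lambda\rho+2\lambda\sigma].
\end{equation}

Follow $P$ from $z$ towards either endpoint. We claim that if a corner $x$ is reached after crossing $q$ heavy edges, then after the $(q+1)$-st search of Step~3,
\begin{equation}\label{eq:ind}
d[s,x]\le\ell_x+10q\eps\sigma .
\end{equation}
For $q=0$ this holds because $F_2$ contains $E_2$ and the edge $s-z$.

Suppose that~\eqref{eq:ind} holds for $x$ and that the next segment is a heavy edge $(x,y)$. Then $q\le1$. Since this edge has share $1$, we also have $\lambda:=\lambda_x\le2$. Put $e=10q\eps\sigma\le\sigma$. By~\eqref{eq:near} and $w(x,y)\in[\rho,\rho+\sigma]$:
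\begin{itemize}[itemsep=1pt]
\item both $\ell_x+e$ and $\lambda r(x)$ lie in $[\lambda\rho,\ \lambda\rho+4\sigma]$;
\item both $w(x,y)+\lambda r(x)$ and $(\lambda+1)r(y)$ lie in $[(\lambda+1)\rho,\ (\lambda+1)\rho+6\sigma]$.
\end{itemize}
So the product for $\lambda$ in Step~3(b), with inner index $x$, gives
\[
d[s,y]\le\ell_x+e+w(x,y)+10\eps\sigma=\ell_y+10(q+1)\eps\sigma .
\]
The next search carries this bound along the following segment, which lies in $E_2$. This proves~\eqref{eq:ind}.

The two directions together cross at most two heavy edges. Hence $d[s,u]\le\ell_u+e_u$ and $d[s,v]\le\ell_v+e_v$, where $e_u,e_v\ge0$ and $e_u+e_v\le20\eps\sigma\le\sigma$. Moreover $\lambda_u+\lambda_v=4$ and $\ell_u+\ell_v=\Delta+2\rho$. By~\eqref{eq:near}, $|\ell_u+e_u-\lambda_ur(u)|\le6\sigma$, and the same holds for $v$. The product for $\lambda_u$ in Step~4, with inner index $s$, therefore gives
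\[
d[u,v]\le\Delta+2\rho+20\eps\sigma+12\eps\sigma=\Delta+2\rho+\sigma=2\Delta .\qedhere
\]
\end{proof}

\subsection{Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Correctness follows from Lemmas~\ref{lem:cases}, \ref{lem:three} and~\ref{lem:rigid}. As in Section~\ref{sec:warm}, the preprocessing, the searches and the direct work in \Extend{} take $\tO(n^2t)=\tO(n^{2+b})$ time. There are $O(\log n)$ shifted products, and each meets the conditions of Lemma~\ref{lem:shift}. Theorem~\ref{thm:en} is applied once, with $\gamma=1-2b$. This proves the general bound.

For $b\le\frac14$, Theorem~\ref{thm:fmm} gives $\omega(1,1-2b,1)\le2-2b+\frac1{4(1-2b)}$. This expression equals $2+b$ when $24b^2-12b+1=0$. The root $b=\frac{3-\sqrt3}{12}$ gives the exponent $\frac{27-\sqrt3}{12}<2.10566244$.
\end{proof}

\section{Extending Estimates Across Balls}\label{sec:ext}

We now prove Lemma~\ref{lem:ext}. For every $x\in V$, split the set $\{u:x\in\ball(u)\}$ into \emph{lists} of at most $t^2$ entries, using as few lists as possible but at least one. This gives lists $L_1,\dots,L_N$, and $N=\tO(n)$ by Observation~\ref{obs:size}. Let $x_i$ be the vertex whose set produced $L_i$. For $u\in L_i$, put $a_i(u)=\delta(u,x_i)$. For a target $v$, put $D_i(v)=d_0[x_i,v]$, where $d_0$ is a fixed copy of the table at the time of the call.

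The procedure works in levels $k=t^2/2,\,t^2/4,\dots,t$. Every list has at most $2k$ entries when level $k$ starts, and at most $k$ entries when it ends. Within a level, let $\bar L_j$ be a fixed copy of $L_j$ as it was at the start of the level. The entries of the current list $L_i$ that are \emph{covered} by $j$ are
\[
\cov(i,j)=\{u\in L_i\cap\bar L_j: a_j(u)\le a_i(u)\}.
\]

\begin{algo}[\Extend]\label{alg:ext}
For $k=t^2/2,\,t^2/4,\dots,t$, perform Steps 1--5.
\begin{enumerate}
\item \emph{Cover.} Set $F=\varnothing$. Draw $\lceil4\log_2n\rceil$ batches, each of $\lceil N/t\rceil$ independent uniform indices from $\{1,\dots,N\}$. For each drawn index $j$ in turn:
\begin{itemize}[itemsep=0pt]
\item add to $F$ the edges $(x_j,u)$ for $u\in\bar L_j$, with weights $a_j(u)$;
\item for every $i$ with $|\cov(i,j)|\ge k/t$, add to $F$ a \emph{shortcut} $(x_i,x_j)$ of weight $2\min_{u\in\cov(i,j)}a_i(u)$, and delete $\cov(i,j)$ from $L_i$.
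\end{itemize}
Then run $\Search(V,F)$.

\item \emph{Split.} Call $i$ \emph{long} if $|L_i|>k$. For long $i$, let the \emph{head} $K_i$ consist of $k$ entries of $L_i$ with smallest $a_i$. Let the \emph{tail} be $T_i=L_i\setminus K_i$, and put $\theta_i=\max_{u\in K_i}a_i(u)$. Two long indices are \emph{linked} if their heads intersect. Form a set $R$ by keeping each long index independently with probability $\min\{1,4\ln n/t^2\}$.

A long index $i$ is \emph{active for $v$} if $\theta_i\le r(v)\le D_i(v)$. For such an index define
\[
\sigma_i(v)=D_i(v)-\theta_i,\qquad
\kappa_i(v)=3\bigl(D_i(v)+\theta_i\bigr)+\sigma_i(v),\qquad
\kappa_i^+(v)=\kappa_i(v)+\sigma_i(v).
\]

\item \emph{Route through $R$.} For $u,v\in V$ and $j\in R$, let
\[
A[u,j]=\min\{a_i(u)+\theta_i+\theta_j:\ i\text{ is linked to }j\text{ and }u\in T_i\},
\]
where $\min\varnothing=\infty$. Let $B[j,v]=D_j(v)$ if $j$ is active for $v$, and $B[j,v]=\infty$ otherwise. Update $d$ with a shifted product of $A$ and $B$ with potentials $(0,\,3\theta,\,4r)$.

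\item \emph{Test.} For long $i$ and $j\in R$, let $A^*[i,j]=0$ if $i$ and $j$ are linked. Let $B^*[j,v]=\kappa_j(v)$ if $j$ is active for $v$. All other entries are $\infty$. Compute a shifted product $C^*$ of $A^*$ and $B^*$ with potentials $(0,\,0,\,6r)$.

\item \emph{Scan.} For every $v$ and every $i$ that is active for $v$ and has $C^*[i,v]>\kappa_i^+(v)$, update $d[u,v]$ with $a_i(u)+D_i(v)$ for all $u\in T_i$. Then set $L_i=K_i$ for every long $i$.
\end{enumerate}
After the last level, update $d[u,v]$ with $a_i(u)+D_i(v)$ for all $v$, all $i$ and all $u\in L_i$.
\end{algo}

When the target $v$ is fixed, we omit it from $D_i$, $\sigma_i$, $\kappa_i$ and $\kappa_i^+$. If $i$ is active for $v$, then
\begin{equation}\label{eq:act}
\theta_i\in[r(v)-\sigma_i,\ r(v)],\qquad D_i\in[r(v),\ r(v)+\sigma_i].
\end{equation}

\subsection{Proof of Approximation}

\begin{lemma}\label{lem:extlow}
\Extend{} keeps $d\ge\delta$.
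\end{lemma}
\begin{proof}
For $u\in\cov(i,j)$ we have $\delta(x_i,x_j)\le a_i(u)+a_j(u)\le2a_i(u)$. So every shortcut weighs at least the distance between its endpoints. If $i$ and $j$ are linked, then $\delta(x_i,x_j)\le\theta_i+\theta_j$, so $A[u,j]\ge\delta(u,x_j)$. Finally $D_j(v)\ge\delta(x_j,v)$. The triangle inequality now covers every update, since $C^*$ is never used to update $d$.
\end{proof}

\begin{lemma}\label{lem:extup}
Let $u$ be an entry of the initial list $L_i$, and put $a=a_i(u)$. If $a\le r(v)\le D_i(v)$, then $d[u,v]\le2(a+D_i(v))$ when \Extend{} ends.
\end{lemma}
\begin{proof}
The entry $u$ survives all levels, or is deleted in a covering step, or is removed as part of a tail. If it survives, the final updates give $d[u,v]\le a+D_i$.

Suppose that it is deleted as a member of $\cov(i,j)$. Then $F$ contains a shortcut $(x_i,x_j)$ of weight at most $2a$ and an edge $(x_j,u)$ of weight at most $a$. The search from $v$ gives $d[u,v]\le D_i+3a$. This is at most $2(a+D_i)$, because $a\le D_i$.

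Suppose that $u\in T_i$ at some level. Then $\theta_i\le a\le r(v)\le D_i$, so $i$ is active for $v$. If the tail is scanned for $v$, then $d[u,v]\le a+D_i$. Otherwise $(A^*\star B^*)[i,v]\le C^*[i,v]\le\kappa_i^+$. So some $j\in R$ is linked to $i$, is active for $v$, and has $\kappa_j\le\kappa_i^+$. Dividing by $3$,
\begin{equation}\label{eq:key}
D_j+\theta_j\le D_i+\theta_i+\tfrac23\sigma_i-\tfrac13\sigma_j .
\end{equation}
We have $A[u,j]\le a+\theta_i+\theta_j$ and $B[j,v]=D_j$. By~\eqref{eq:act} and $a\in[\theta_i,r(v)]$,
\[
|(a+\theta_i+\theta_j)-3\theta_j|\le2\sigma_i+2\sigma_j,\qquad
|D_j+3\theta_j-4r(v)|\le3\sigma_j .
\]
Apply~\eqref{eq:shift} to the product of Step~3 with inner index $j$, and then use~\eqref{eq:key}:
\begin{align*}
d[u,v]&\le a+\theta_i+\theta_j+D_j+\eps(2\sigma_i+5\sigma_j)\\
&\le a+2\theta_i+D_i+\bigl(\tfrac23+2\eps\bigr)\sigma_i-\bigl(\tfrac13-5\eps\bigr)\sigma_j\\
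&\le a+2\theta_i+D_i+\sigma_i\ =\ a+\theta_i+2D_i\ \le\ 2(a+D_i).\qedhere
\end{align*}
\end{proof}

\subsection{Running Time}

Fix a level $k$. The main task is to bound the cost of the scans. We first show that the covering step leaves few large overlaps. Define
\[
\Phi_i=\sum_{j:\ |\cov(i,j)|\ge k/t}|\cov(i,j)| ,
\]
where $j$ ranges over all $N$ indices, whether drawn or not.

\begin{lemma}\label{lem:cover}
With high probability, $\Phi_i\le4kt$ for every $i$ after Step~1.
\end{lemma}
\begin{proof}
During Step~1 the list $L_i$ only shrinks and the copies $\bar L_j$ are fixed. So $\Phi_i$ never increases. Conditioned on the past, the next draw deletes exactly $\Phi_i/N$ entries of $L_i$ in expectation.

Condition on everything before a batch, and let $\Phi'$ be the value of $\Phi_i$ after that batch. Each of its at least $N/t$ draws deletes at least $\mathbb E[\Phi']/N$ entries in expectation. At most $2k$ entries can be deleted altogether, so $\mathbb E[\Phi']\le2kt$. By Markov's inequality, $\Phi'>4kt$ with probability at most $\frac12$. The probability that this happens in every batch is at most $n^{-4}$. A union bound over $i$ completes the proof.
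\end{proof}

Fix a target $v$. Order its active indices by $\kappa_i^+$, breaking ties by index. This order does not depend on $R$. Call an active index \emph{isolated} if it is linked to fewer than $t^2$ earlier active indices.

\begin{lemma}\label{lem:hit}
With high probability, for every $v$, only tails of isolated indices are scanned.
\end{lemma}
\begin{proof}
Let $i$ be active and not isolated. Except with probability $n^{-4}$, the set $R$ contains an earlier active index $j$ that is linked to $i$. Since $\kappa_j=4D_j+2\theta_j$, we have $|\kappa_j-6r(v)|\le4\sigma_j$ by~\eqref{eq:act}. Hence
\[
C^*[i,v]\le\kappa_j+4\eps\sigma_j\le\kappa_j^+\le\kappa_i^+ ,
\]
and $T_i$ is not scanned for $v$. Take a union bound over the $\tO(n^2)$ pairs $(i,v)$.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $\Phi_i\le4kt$ for all $i$ after Step~1. Then for every target $v$, the set $Y$ of isolated indices satisfies $k|Y|\le13nt$.
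\end{lemma}
\begin{proof}
Let $y_u$ be the number of indices $i\in Y$ with $u\in K_i$, and put $M=\sum_{u\in V}y_u=k|Y|$. Then
\[
\sum_{u\in V}\binom{y_u}2=\sum_{\{i,j\}\subseteq Y}|K_i\cap K_j| .
\]
Only linked pairs contribute. Charging each linked pair to its later index shows that $Y$ contains at most $t^2|Y|$ of them.

A vertex $u\in K_i\cap K_j$ has $a_j(u)\le a_i(u)$ or $a_i(u)\le a_j(u)$. Therefore
\[
|K_i\cap K_j|\le|\cov(i,j)|+|\cov(j,i)| ,
\]
where both sets are taken at the end of Step~1. Sum this inequality over the linked pairs in $Y$. The terms smaller than $k/t$ contribute at most $2t^2|Y|\cdot k/t=2tM$. The other terms contribute at most $\sum_{i\in Y}\Phi_i\le4tM$. Thus
\[
\sum_{u\in V}y_u^2=M+2\sum_{u\in V}\binom{y_u}2\le M+12tM\le13tM .
\]
By the Cauchy--Schwarz inequality, $M^2\le n\sum_uy_u^2\le13ntM$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
Lemmas~\ref{lem:extlow} and~\ref{lem:extup} give the approximation guarantee. We bound the time for one level, recalling that $k\le t^2$.

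\begin{itemize}
\item \textbf{Step 1.} There are $\tO(n/t)$ draws. For each we mark $\bar L_j$ and read all lists, in $O(Nk)$ time. This totals $\tO(n^2t)$. The drawn lists add $\tO(nk/t)$ edges to $F$. Every shortcut for $i$ deletes at least $k/t$ of its at most $2k$ entries, so each $i$ gets at most $2t$ shortcuts. Hence $|F|=\tO(nt)$, and the search takes $\tO(n^2t)$ time.

\item \textbf{Steps 2--4.} With high probability $|R|=\tO(n/t^2)$. For each $j\in R$ we mark $K_j$ and read all lists. This finds the indices linked to $j$ and fills column $j$ of $A$ and of $A^*$, in $\tO(nk)$ time. The total is $\tO(n^2)$, which also covers sorting the lists and building $B$ and $B^*$. The two shifted products have the stated dimensions.

\item \textbf{Step 5.} The tests take $O(Nn)$ time. Every tail has at most $k$ entries. By Lemmas~\ref{lem:cover}, \ref{lem:hit} and~\ref{lem:count}, with high probability at most $13nt$ entries are scanned for each target. This totals $O(n^2t)$.
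\end{itemize}

There are $O(\log n)$ levels. After the last one every list has at most $t$ entries, so the final updates take $O(Nnt)=\tO(n^2t)$ time.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conc}

For dense weighted graphs, stretch $2$ now costs no more than the best known bounds for stretch $\frac73$, both with and without FMM. We do not reach a quadratic exponent, and we know of no lower bound that excludes one.

\begin{question}\label{q:quad}
Can weighted $2$-APASP be computed in $n^{2+o(1)}$ time without proving $\omega=2$?
\end{question}

Any progress on Question~\ref{q:quad} must speed up the following Boolean problem, which is the unweighted core of \Extend. Given $n\times n$ Boolean matrices $H$ and $Y$, find a Boolean matrix $C$ with
\[
HY\le C\le HH^{\mathsf T}HY .
\]
To see this, build a three-layer graph in which the edges of $H$ have weight $1$ and the edges of $Y$ have weight $2$. A nonzero entry of $HY$ gives a path of weight $3$. A path between the outer layers uses an odd number of edges of each kind, so a zero entry of $HH^{\mathsf T}HY$ forces distance at least $7$. Hence every $\alpha$-APASP with $\alpha<\frac73$ yields such a matrix $C$.

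Finally, Theorem~\ref{thm:alg} needs integer weights, because shifted products are computed scale by scale. For arbitrary real weights, the best algebraic bound for stretch $2$ remains $n^{\omega+o(1)}$~\cite{BKW}.

\begin{question}
Can the exponent of Theorem~\ref{thm:alg} be attained for arbitrary real weights, with no dependence on $\Wm$?
\end{question}

\end{document}
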